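# Average-Case #P-Hardness on Uniformly Random Graphs: Reliability, Potts Models and the Tutte Polynomial

Claude

*Autonomous unpublished manuscript*

## Abstract

We give randomized polynomial-time reductions from worst-case #P to classical counting problems on the unweighted random graph $G(N,1/2)$. We prove that:

- evaluating the Tutte polynomial on an $N^{-1/1000}$ fraction of all $N$-vertex graphs is #P-hard, at every rational point $(x,y)$ with $(x-1)(y-1)\neq1$ and $y\notin\{-1,0,1\}$;
- in particular, network reliability, Ising and Potts partition functions, and counting strongly connected orientations or nowhere-zero flows are #P-hard on average; and
- the Sherrington–Kirkpatrick partition function with $\pm1$ couplings and Gaussian external fields is #P-hard on average. This answers a question of Gamarnik and Kızıldağ in their model with fields.

The results rest on a framework that hides an arbitrary circuit in an almost uniform graph. An error-detecting code lets us recover the exact number of satisfying assignments from Ising weights that are controlled only modulo one odd number.

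## 1 Introduction

The worst-case complexity of counting in graphs is well understood. A central example is the Tutte polynomial $T(G;x,y)$, whose evaluations include network reliability, numbers of flows and colorings, and Ising and Potts partition functions. Jaeger, Vertigan and Welsh [JVW90] proved that evaluating it is #P-hard everywhere except on the hyperbola $(x-1)(y-1)=1$ and at finitely many special points.

That theorem leaves open whether these quantities are hard for *most* graphs. The permanent is #P-hard on average over large fields [Lip91, CPS99], and so is the partition function of a Gaussian spin glass [GK21]. These proofs move the input along a low-degree curve, so they need weights that take many values. Gamarnik and Kızıldağ [GK21] leave the case of $\pm1$ couplings open. For unweighted random graphs there are worst-case to average-case reductions for counting small patterns [BBB19, DLV20], but these do not give #P-hardness. We know of no natural counting problem previously shown to be #P-hard on $G(N,1/2)$.

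We show that almost all of the rational Tutte plane has this property.

**Theorem 1.1 (Informal).** *At every rational point off the lines $y=-1,0,1$, the Jaeger–Vertigan–Welsh dichotomy also holds for uniformly random graphs.*

Some exception is necessary. For an integer $k\ge3$, the value $T(G;1-k,0)$ is proportional to the number of proper $k$-colorings. It is #P-hard in the worst case, but it is zero for almost every graph.

### 1.1 Our Results

We say that a problem is *#P-hard with success probability $\epsilon$* if the following holds. Given any oracle that, for all large input sizes, answers a random input correctly with probability at least $\epsilon$, every #P function can be computed in randomized polynomial time with bounded error. The oracle may itself be randomized.

**Theorem 1.2.** *Let $x,y$ be rational, with $(x-1)(y-1)\ne1$ and $y\notin\{-1,0,1\}$. Computing $T(G;x,y)$ for $G\sim G(N,1/2)$ is #P-hard with success probability $N^{-1/1000}$. If $|y|>1$, this remains true when relative error $|y|^{-2N^{4/3}}$ is allowed.*

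| Quantity, up to an easily computed factor | Point $(x,y)$ |
|---|---|
| Connected spanning subgraphs | $(1,2)$ |
| All-terminal reliability with rational failure probability $f\in(0,1)$ | $(1,1/f)$ |
| Strongly connected orientations | $(0,2)$ |
| Nowhere-zero $\mathbb Z_k$-flows, $k\ge3$ | $(0,1-k)$ |
| Ferromagnetic or antiferromagnetic $q$-state Potts model, $q\ge 2$ | $(x-1)(y-1)=q$, rational $y>0$, $y\neq1$ |

*Table 1: Some problems that are #P-hard on average by Theorem 1.2.*

Our second result uses the finite-precision spin glass model of [GK21], with $\pm1$ couplings. The couplings $J_{uv}\in\{\pm1\}$ on pairs from $[n]$ are independent and uniform. The field weights $B_v,B'_v$ are independent copies of $\lfloor 2^Le^{g}\rfloor$, where $g$ is a standard Gaussian. Let $w_{+1}\ne w_{-1}$ be positive rationals, for instance roundings of $e^{\pm\beta/\sqrt n}$. We assume that $L$ and $w_{\pm1}$ are computable in time $\mathrm{poly}(n)$. The partition function is
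$$Z_{\rm SK}(J,B,B')=\sum_{S\subseteq[n]}\ \prod_{v\in S}B_v\prod_{v\notin S}B'_v\prod_{u\in S,\,v\notin S}w_{J_{uv}}.$$

**Theorem 1.3.** *For every positive integer $k$ there is a constant $c_k$ such that, if $c_k\log n\le L\le \mathrm{poly}(n)$, then computing $Z_{\rm SK}$ is #P-hard with success probability $n^{-k}$.*

### 1.2 Technical Overview

**Hiding a circuit in a random graph.** Both reductions pass through Ising sums with vertex weights. Write $e(X)$ for the number of edges inside $X$, and $\#\Phi$ for the number of satisfying assignments of a circuit $\Phi$. The *size* of a circuit is its number of inputs and gates, and gates have fan-in at most two. For odd $p\geq 3$, congruences modulo powers of $p$ are taken in the ring of rationals with denominator coprime to $p$.

**Theorem 1.4.** *There is a randomized polynomial-time algorithm that takes a circuit $\Phi$ of size $m$ and outputs a graph $F$ on $n=m^{11}$ vertices, a vertex set $C$, and labels $b_v\in\{0,1\}$ and $\varphi_v\in\{0,\dots,7\}$ for $v\in C$, with the following properties.*

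1. *$F$ is within total variation distance $2^{-\Omega(n)}$ of $G(n,1/2)$.*
2. *With probability $1-2^{-\Omega(m)}$ the output is **sound**, in the following sense. Take any odd $p\ge3$ and any rationals $t\equiv-1$ and $\lambda_v\equiv(-1)^{b_v}\pmod p$. Let*
$$I=\sum_{X\subseteq C}t^{e(X)}\prod_{v\in X}\lambda_v,$$
*and let $I_0$ be the same sum restricted to the sets with $\sum_{v\in X}\varphi_v\equiv0\pmod 8$. Then $I$ is invertible modulo $p$, and*
$$\#\Phi\equiv2^m(2I_0/I-1)\pmod{p^m}.$$

Since $0\le\#\Phi<p^m$, the two sums determine $\#\Phi$.

The difficulty is that a constant fraction of all pairs interact. When $t=-1$, the summand is the sign of a quadratic form over $\mathbb F_2$, and a linear change of variables removes the unwanted interactions. But $t$ is dictated by the problem, and we can only arrange $t\equiv-1\pmod p$. Modulo $p^m$, the discrepancy is a polynomial of degree less than $2m$. We encode the circuit so that this polynomial multiplies $I$ and $I_0$ by the same unit.

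**From the Tutte polynomial to Ising sums.** The Tutte polynomial is a sum over vertex partitions $\pi$, weighted by $y^{-\mathrm{cut}(\pi)}$. Some absolute value on $\mathbb Q$, real or $\ell$-adic, makes $y$ large. In a dense graph, partitions that split off $k$ vertices then occupy their own range of digits, and we can read off their total.

We take $k$ of order roughly $N^{1/3}$. The leading terms split off one block, which consists of all vertices of very low degree and a subset of the vertices whose degree is near a threshold. The sum over that subset is an Ising sum with $t=y^2$.

**Controlling the vertex weights.** Adding an edge from a near-threshold vertex to a vertex of ordinary degree multiplies the weight of the first vertex by $y^{-1}$. Adding a few such edges is statistically invisible. This lets the oracle supply very accurate values of a univariate polynomial. We list-decode these values and extrapolate to a point where the unwanted vertices have negligible weight.

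### 1.3 Comparison to Prior Work

The closest hardness results are those of Lipton [Lip91] and Cai, Pavan and Sivakumar [CPS99] for the permanent over large fields, and that of Gamarnik and Kızıldağ [GK21] for Gaussian couplings. Theorem 1.3 tolerates the same success probability as [GK21], while each coupling is a single bit. In Theorem 1.2 the input has no weights at all.

Goldreich and Rothblum [GR18] reduced worst-case clique counting to a specially constructed distribution. Boix-Adserà, Brennan and Bresler [BBB19] reached Erdős–Rényi graphs, and Dalirrooyfard, Lincoln and Vassilevska Williams [DLV20] treated other patterns. The overhead of the last two reductions grows at least exponentially with the size of the pattern.

On the algorithmic side, Alon, Frieze and Welsh [AFW95] gave a fully polynomial randomized approximation scheme for $T(G;x,y)$ on dense graphs when $x\ge1$ and $y>1$. Hardness in that region therefore requires high precision.

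We use several known ideas.

- Ghosh, Hangleiter and Helsen [GHH24] suggested that dense random graph states are universal. Ascoli, Frederickson, Frederickson, McFarland and Post [AFF+26] proved nonconstructively that $G(n,1/2)$ is pivot-minor universal on $\Omega(\sqrt n)$ vertices. Our proof that $F$ is nearly uniform is a second-moment argument related to theirs. We plant the required structure, so we never have to search for it.
- The use of Reed–Muller weights modulo 8 to protect a phase comes from magic-state distillation [BK05, BH12].
- Extrapolation from small perturbations of a random input appears in [AA13].
- Our decoders follow Sudan's interpolation method [Sud97]. Arora and Khot [AK03] studied list decoding from approximate real values.
- The final amplification is due to Cai and Hemachandra [CH91].

## 2 Preliminaries

We identify sets with their indicator vectors and write $f(X)=\sum_{v\in X}f_v$. The number of edges leaving a set $S$ is $\mathrm{cut}(S)$. The number of edges between different blocks of a partition $\pi$ is $\mathrm{cut}(\pi)$. We write $(a)_j=a(a-1)\cdots(a-j+1)$. Distance between distributions means total variation distance. Implicit constants may depend on $x$ and $y$. We assume that $m$ is large, padding circuits with unused gates if necessary.

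**Fact 2.1.** *Let $r=r_1/r_2\notin\{0,\pm1\}$ be in lowest terms, and let $p$ be the odd part of $r_1^2+r_2^2$. Then $p\ge3$, $r$ is invertible modulo $p$, and $r^2\equiv-1\pmod p$.*

Indeed, $r_1^2+r_2^2$ is at least 5, is not divisible by 4, and is coprime to $r_1r_2$.

**Fact 2.2.** *If a random variable has a unimodal density, or a unimodal mass function on $\mathbb Z$, bounded by $\eta$, then adding a positive integer $j$ changes its law by at most $j\eta$.*

**Lemma 2.3 ([CH91]).** *Suppose that a randomized polynomial-time oracle algorithm outputs $\#\Phi$ with probability at least $1/\mathrm{poly}(m)$ for every circuit $\Phi$ of size $m$. Then, with the same oracle, every #P function can be computed in randomized polynomial time with bounded error.*

*Proof.* By repetition, for any #P function we can produce a polynomial-size list that contains the correct value except with exponentially small probability. By [Val79], it suffices to compute $s\times s$ permanents modulo a prime $P>2^ss!$ with polynomially many bits.

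Let $A(z)$ be a matrix of polynomials of degree less than $s$ whose values at $1,\dots,s$ are the minors along the first row. Lift its coefficients to nonnegative integers and substitute a large power of 2 for $z$. The resulting permanent is a single #P value that encodes the polynomial $\mathrm{per}\,A(z)$. We therefore obtain a short list of polynomials over $\mathbb F_P$ containing $\mathrm{per}\,A(z)$.

With overwhelming probability, distinct members of the list differ at a random point $z_0$. One recursive call, on $A(z_0)$, identifies the correct member. Laplace expansion then gives the answer. ∎

### 2.1 The Tutte Polynomial

Fix $(x,y)$ as in Theorem 1.2, and put $q=(x-1)(y-1)$. For a connected graph on $N$ vertices,
$$T(G;x,y)=\sum_{A\subseteq E(G)}(x-1)^{k(A)-1}(y-1)^{|A|+k(A)-N},$$
where $k(A)$ is the number of components of the spanning subgraph with edge set $A$. We use the expansion over vertex partitions
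$$\mathcal Z(G):=y^{-|E(G)|}(y-1)^{N-1}T(G;x,y)=\sum_{\pi}(q-1)_{|\pi|-1}\,y^{-\mathrm{cut}(\pi)}.\tag{1}$$

To verify it, first let $q$ be a positive integer. Both $\sum_Aq^{k(A)}(y-1)^{|A|}$ and $\sum_\pi(q)_{|\pi|}y^{|E(G)|-\mathrm{cut}(\pi)}$ count $q$-colorings with weight $y$ per monochromatic edge. Hence they agree as polynomials in $q$. Dividing both polynomials by $q$ gives (1) for every $q$, including $q=0$.

### 2.2 Reading Off Digits

Write $y=y_1/y_2$ in lowest terms. If $|y|>1$, let $\|\cdot\|$ be the usual absolute value. Otherwise, let it be the $\ell$-adic absolute value for a prime $\ell$ dividing $y_2$. Extend it to algebraic numbers. In both cases
$$\Lambda:=\|y\|>1,\qquad\text{and}\qquad 1/|j|\le\|j\|\le|j|\ \text{ for nonzero integers } j.$$
For a polynomial $g$, let $\|g\|_1$ be the sum of the norms of its coefficients.

**Lemma 2.4.** *Let $h_0<\dots<h_r$ be integers with consecutive gaps at least $g$, and let $\Delta\le M$ be positive integers with $\Lambda^g>2(r+1)M^2$. Suppose that $\Delta w_0,\dots,\Delta w_r$ are integers in $[-M,M]$. Given the parameters and a rational $V$ with*
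$$\Big\|V-\sum_j y^{-h_j}w_j\Big\|\le\Lambda^{-h_r-g},$$
*we can compute all $w_j$ in time polynomial in the input length and $\max_j|h_j|$.*

*Proof.* Suppose that $w_0,\dots,w_{j-1}$ are known. Subtract their terms from $V$ and multiply by $\Delta y^{h_j}$. The result is within $(r+1)M\Lambda^{-g}<1/(2M)$ of $\Delta w_j$. Only one integer in $[-M,M]$ is this close. We find it by rounding in the real case, and by reducing modulo the least power of $\ell$ above $2M$ in the $\ell$-adic case. ∎

**Lemma 2.5.** *Let $g$ be a polynomial of degree at most $D$, where $D\ge1$. If $\|g(y^{-\tau})\|\le\eta$ for $D+1$ distinct integers $\tau\in[1,h]$, then $\|g\|_1\le\eta\Lambda^{O(Dh)}$.*

*Proof.* The points $y^{-\tau}$ have norm at most 1 and pairwise distances at least $(\Lambda-1)\Lambda^{-h}$. Apply Lagrange's formula. ∎

## 3 Framework

This section proves Theorem 1.4. Put $d=2m$. We first turn the circuit into a code.

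**Lemma 3.1.** *In polynomial time we can construct linear codes $\mathcal C_0\subseteq\mathcal C\subseteq\mathbb F_2^k$, with $m\le k=O(m^4)$, and labels $\varphi\in\mathbb Z_8^k$, such that:*

*(a) the fraction of $\mathbf x\in\mathcal C$ with $\varphi(\mathbf x)=0$ is $\frac12+\#\Phi/2^{m+1}$;*

*(b) $\varphi(\mathbf x+\mathbf x_0)=\varphi(\mathbf x)$ for all $\mathbf x\in\mathcal C$ and $\mathbf x_0\in\mathcal C_0$;*

*(c) no nonzero vector of weight at most $d$ is orthogonal to $\mathcal C_0$.*

*Proof.* Introduce a variable for each of the $m$ inputs and gates. The gate conditions and the output condition are quadratic equations $g_j=0$ over $\mathbb F_2$, with exactly $\#\Phi$ common solutions. With new variables $\mu_j$, put $f=\sum_j\mu_jg_j$. This polynomial has $O(m)$ monomials, each of degree between 1 and 3. It vanishes on a $\frac12+\#\Phi/2^{m+1}$ fraction of its assignments $a$.

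For bits $a_1,a_2,a_3$ we have the integer identity
$$4a_1a_2a_3=a_1+a_2+a_3-(a_1\oplus a_2)-(a_1\oplus a_3)-(a_2\oplus a_3)+(a_1\oplus a_2\oplus a_3).$$
Apply it to each monomial, repeating a variable if the degree is below 3. This gives $O(m)$ linear forms $L_i$ and signs $\epsilon_i$ such that
$$\sum_i\epsilon_iL_i(a)\equiv4f(a)\pmod 8,$$
where bits are read as integers.

Choose $r$ with $2^r\le d+1<2^{r+1}$. Every polynomial $P$ of degree at most $r$ on $\mathbb F_2^{3r+1}$ has weight divisible by 8. To see this, expand the XOR of its monomials over the integers. A product of $j$ monomials has coefficient $(-2)^{j-1}$, which is divisible by 8 when $j\ge4$. When $j\le3$, the sum of the product over the cube is divisible by $2^{3r+1-jr}$, and $(j-1)+(3r+1-jr)\ge3$.

Consider all tuples $(a,(P_i)_i)$ in which each $P_i$ is such a polynomial and $P_i(0)=L_i(a)$. The codeword of a tuple lists the values of every $P_i$ at all nonzero points. These codewords form $\mathcal C$, and those arising from $a=0$ form $\mathcal C_0$. The length is at least $m$ and at most $O(m)\cdot O(d^3)$.

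Give the label $-\epsilon_i$ to every coordinate belonging to $P_i$. By the divisibility just proved,
$$\varphi(\mathbf x)\equiv\sum_i\epsilon_iP_i(0)\equiv4f(a)\pmod 8.$$
A uniform tuple gives a uniform codeword, so (a) and (b) follow.

The Reed–Muller code of degree $r$ has dual distance $2^{r+1}>d+1$ [MS77]. So we can prescribe the values of any $P_i$ at up to $d$ nonzero points while keeping $P_i(0)=0$. This gives (c). ∎

*Proof of Theorem 1.4.* Let $M$ consist of $d+1$ stacked copies of a $k\times k$ matrix with kernel $\mathcal C$. Its image has dimension at most $k$, and every nonzero vector in its image has weight greater than $d$.

Split $[n]$ into a set $D$ indexing the columns of $M$, a set $\Gamma$ indexing its rows, and a pool $\Pi$. Let $\mathcal T=D\cup\Gamma$. Then $|\mathcal T|^2=O(m^{10})=o(n)$. We build $F$ as follows, writing $A$ for its adjacency matrix over $\mathbb F_2$.

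1. Sample all pairs not contained in $\mathcal T$ independently and uniformly.
2. Choose a uniform subset $\Pi_1\subseteq\Pi$. Let $H\subseteq\Pi_1$ index the lexicographically first row basis of the principal submatrix $A_{\Pi_1}$. Since this matrix is symmetric, $A_H$ is invertible. Put $\Psi=A_H^{-1}A_{H,\mathcal T}$.
3. For $\mathbf s=(\mathbf x,\mathbf u)\in\mathbb F_2^D\times\mathbb F_2^\Gamma$, write the quadratic function
$$e(\Psi\mathbf s)+\mathbf u^{\top}M\mathbf x\pmod 2$$
in its unique form $\sum_{vw\in E'}\mathbf s_v\mathbf s_w+\sum_vb_v\mathbf s_v$. Take $E'$ as the set of edges inside $\mathcal T$.
4. Put $C=\mathcal T\cup H$. Set $b_v=0$ on $H$. Use the labels $\varphi$ of Lemma 3.1 on $D$, and set $\varphi_v=0$ elsewhere.

For $\mathbf z\in\mathbb F_2^H$ we have $e(\mathbf z+\Psi\mathbf s)\equiv e(\mathbf z)+\mathbf z^\top A_{H,\mathcal T}\mathbf s+e(\Psi\mathbf s)\pmod 2$. Hence every $X=(\mathbf x,\mathbf u,\mathbf z)\subseteq C$ satisfies
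$$e(X)+b(X)\equiv e(\mathbf z+\Psi\mathbf s)+\mathbf u^\top M\mathbf x\pmod 2.\tag{2}$$

**Claim: $F$ is nearly uniform.** Let $\xi_v\in\mathbb F_2^\Pi$ be the neighborhood of $v\in\mathcal T$ in the pool. Let $\Omega$ be $A_H^{-1}$, padded with zeros to a $\Pi\times\Pi$ matrix. The edge indicators inside $\mathcal T$ are the bits $\xi_v^\top\Omega\xi_w$, plus constants determined by $M$. We show that these bits are nearly uniform given the edges from step 1.

Fix a nonempty set $\mathcal Q$ of pairs in $\mathcal T$. Consider the corresponding Fourier coefficient of the conditional law. Its expected square is
$$\mathbb E\,(-1)^{\sum_{vw\in\mathcal Q}\xi_v^\top(\Omega+\Omega')\xi_w},$$
where $\Omega'$ and $H'$ come from a second independent subset $\Pi_2$.

Pick a vertex $v$ covered by $\mathcal Q$. The average over $\xi_v$ vanishes unless the uniform vector $\sum_{w:vw\in\mathcal Q}\xi_w$ lies in the kernel of $\Omega+\Omega'$. So the expression is at most $\mathbb E\,2^{-\mathrm{rank}(\Omega+\Omega')}$. The rows indexed by $H\setminus H'$ are independent in $\Omega$ and zero in $\Omega'$. Therefore
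$$\mathrm{rank}(\Omega+\Omega')\ge|H\setminus H'|\ge|\Pi_1\setminus\Pi_2|-\dim\ker A_{\Pi_1}.$$

For a uniform graph on $j$ vertices, a fixed nonzero vector lies in the kernel of the adjacency matrix with probability $2^{1-j}$. The expected size of the kernel is thus at most 3. The expected squared Fourier coefficient is consequently at most
$$3\,\mathbb E\,2^{-|\Pi_1\setminus\Pi_2|}=3(7/8)^{|\Pi|}.$$
By Parseval and Cauchy–Schwarz, the distance from uniform is at most $\big(3\cdot2^{|\mathcal T|^2}(7/8)^{|\Pi|}\big)^{1/2}=2^{-\Omega(n)}$.

**Claim: characters of low weight cancel.** Let $\Psi_\Gamma$ consist of the columns of $\Psi$ indexed by $\Gamma$. With probability $1-2^{-\Omega(m)}$, every nonzero $(\eta_u,\eta_z)\in\mathbb F_2^\Gamma\times\mathbb F_2^H$ of weight at most $d$ satisfies
$$\eta_u+\Psi_\Gamma^\top\eta_z\notin\mathrm{Im}\,M.\tag{3}$$
If $\eta_z=0$, this follows from the minimum weight of $\mathrm{Im}\,M$. Otherwise, given $H$ and $A_\Pi$, the vector $\Psi_\Gamma^\top\eta_z=A_{\Gamma,H}A_H^{-1}\eta_z$ is uniform. Then (3) fails with probability at most $2^{k-|\Gamma|}=2^{-dk}$. A union bound over at most $(n+1)^d$ vectors suffices.

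Assume (3). Let $\psi(\mathbf x)$ be either the constant 1 or the indicator of $\varphi(\mathbf x)=0$. For $\eta=(\eta_x,\eta_u,\eta_z)$ of weight at most $d$, define
$$\Sigma_\psi(\eta)=\sum_{X\subseteq C}\psi(\mathbf x)(-1)^{e(X)+b(X)+\eta\cdot X}.$$
Apply (2) and change variables to $\mathbf z'=\mathbf z+\Psi\mathbf s$. The coefficient of $\mathbf u$ in the exponent becomes $M\mathbf x+\eta_u+\Psi_\Gamma^\top\eta_z$. By (3), the sum over $\mathbf u$ vanishes unless $(\eta_u,\eta_z)=0$. In that case
$$\Sigma_\psi(\eta)=2^{|\Gamma|}\,\mathfrak g\sum_{\mathbf x\in\mathcal C}\psi(\mathbf x)(-1)^{\eta_x\cdot\mathbf x},\qquad\text{where }\ \mathfrak g=\sum_{\mathbf z'\in\mathbb F_2^H}(-1)^{e(\mathbf z')}.$$
Since $A_H$ is invertible, $\mathfrak g^2=2^{|H|}$. If $\eta_x\ne0$, then by Lemma 3.1(b,c), translation by a suitable element of $\mathcal C_0$ negates the sum over $\mathbf x$. Thus $\Sigma_\psi(\eta)=0$ for every nonzero $\eta$ of weight at most $d$.

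**Claim: (3) implies soundness.** We have $t^{e(X)}\prod_{v\in X}\lambda_v=(-1)^{e(X)+b(X)}\nu(X)$, where
$$\nu(X)=\prod_{vw\in E(F[C])}\big(1-(t+1)X_vX_w\big)\prod_{v\in C}\big(1+((-1)^{b_v}\lambda_v-1)X_v\big).$$
In every factor, the nonconstant coefficient is divisible by $p$. So modulo $p^m$, the polynomial $\nu$ has degree at most $d$.

Substitute $X_v=(1-(-1)^{X_v})/2$, which is allowed because $p$ is odd. This writes $\nu$ modulo $p^m$ as a combination of characters of weight at most $d$, with constant coefficient $\nu_0\equiv1\pmod p$. Only the constant character contributes to $I$ and $I_0$. Modulo $p^m$ we therefore get
$$I\equiv\nu_02^{|\Gamma|}\mathfrak g\,|\mathcal C|,\qquad I_0\equiv\nu_02^{|\Gamma|}\mathfrak g\,|\{\mathbf x\in\mathcal C:\varphi(\mathbf x)=0\}|.$$
The first expression is a unit, and Lemma 3.1(a) completes the proof. ∎

## 4 Worst-Case to Average-Case Reduction for the Tutte Polynomial

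We now prove Theorem 1.2. Given a circuit $\Phi$ of size $m$, set
$$n=m^{11},\qquad\sigma=n^{60},\qquad N=\sigma^6,\qquad R=n^8\sigma,\qquad K=3n^{16}.$$
We have not optimized these exponents. The reduction has four steps.

1. Build graphs $G_1,\dots,G_K$, each nearly uniform and each containing $F$.
2. Extract a number $V_\tau$ from the Tutte evaluation of each $G_\tau$.
3. Show that the $V_\tau$ are approximate values of one polynomial $P$.
4. Extrapolate $P$, despite wrong oracle answers, to a point that reveals $I$ and $I_0$.

### 4.1 Step 1: Sampling the Queries

Let $W$ consist of the last $\sigma$ vertices of $[N]$, and let $V_0$ consist of the other $N_0=N-\sigma$. For a graph $G$ on $[N]$, let $d_0(v)$ denote the degree of $v$ in $G[V_0]$.

Put $\mu_j=N_0\Pr[\mathrm{Bin}(N_0-1,\frac12)=j]$, and let $\theta$ be the least integer with $\mu_\theta\ge1/\sigma$. Stirling's formula gives $N/2-\theta=\Theta(\sqrt{N\log N})$. The ratio $\mu_{j+1}/\mu_j=(N_0-1-j)/(j+1)$ decreases in $j$, and it equals $1+\Theta(\sqrt{\log N}/\sigma^3)$ for $|j-\theta|\le\sigma^3$. Hence
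$$\mu_j=\frac{1+o(1)}\sigma\ \text{ for }|j-\theta|\le2\sigma^2,\qquad\sum_{j\le\theta}\mu_j=\Theta\Big(\frac{\sigma^2}{\sqrt{\log N}}\Big).\tag{4}$$

Define three subsets of $V_0$:
$$Y=\{v:|d_0(v)-\theta|\le n\sigma\},\quad U=\{v:|d_0(v)-\theta|\le R\},\quad B=\{v:d_0(v)<\theta-R\}.$$
Let $J_{uv}=1$ for edges and $J_{uv}=-1$ for non-edges. We call $G$ *typical* if the following hold.

- **(T1)** $n\le|Y|\le3n$, $|U|\le3n^8$ and $\sigma^2/n\le|B|\le\sigma^2$. No $d_0(v)$ is within $3n$ of $\theta\pm n\sigma$.
- **(T2)** All degrees are within $\sigma^3\log N$ of $N/2$. Every vertex has at most $2\sigma/3$ neighbors in $W$. Every vertex of $W$ has degree at least $\theta+\sigma^2$. Every cut with both sides of size at least $N/10$ has at least $N^2/50$ edges.
- **(T3)** $\big|\sum_{u\in B\setminus\{v\}}J_{uv}\big|\le n\sigma$ for every vertex $v$.
- **(T4)** $\big|\sum_{\{u,v\}\subseteq X}\chi_u\chi_vJ_{uv}\big|\le n\sigma|X|$ whenever $|X|\le3\sigma^2$ and $\chi\in\{\pm1\}^X$.

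**Lemma 4.1.** *$G(N,1/2)$ is typical with probability $1-O(1/n)$.*

*Proof.* For (T1), fix an interval contained in $(-\infty,\theta+\sigma^2]$ and count the vertices whose $d_0$ lies in it. For two vertices $u,v$, the events are independent once we condition on the pair $uv$. Their covariance is $(\pi_0-\pi_1)^2/4$, where $\pi_0,\pi_1$ are the two conditional probabilities. Here $\pi_0-\pi_1$ is a difference of two point masses of $\mathrm{Bin}(N_0-2,\frac12)$, each $O(1/(N\sigma))$. So the variance of the count is at most its mean plus 1.

By (4), the means of $|Y|$, $|U|$ and $|B|$ are $(2+o(1))n$, $(2+o(1))n^8$ and $\Theta(\sigma^2/\sqrt{\log N})$. Chebyshev's inequality gives the size bounds. The expected number of vertices violating the last part of (T1) is $O(n/\sigma)$.

For (T2), a vertex of $W$ has degree below $\theta+\sigma^2$ with probability $O(\sigma^2/N)$, by (4). We take a union bound over $W$. The other conditions follow from Chernoff bounds and union bounds.

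For (T3), the edges from $W$ are independent of $B$, so Hoeffding's inequality handles $v\in W$. For $v\in V_0$, let $B_v$ be the set of vertices of degree below $\theta-R$ in $G[V_0\setminus\{v\}]$. This set is independent of the edges at $v$, and $B\setminus\{v\}\subseteq B_v\subseteq B\cup U$. When $|B_v|\le2\sigma^2$, the sum over $B_v$ exceeds $n\sigma/2$ in absolute value with probability at most $2e^{-n^2/16}$. A union bound over $v$, together with (T1), gives (T3).

For (T4), each signed set fails with probability at most $2e^{-n^2\sigma^2}$, and there are at most $(2N+1)^{3\sigma^2}$ signed sets. ∎

**The base graph.** Call a graph on $V_0$ *stable* if $|Y|\ge n$ and no modification of the edges inside $Y$ changes the set $Y$. This is easy to test, and (T1) implies it.

Sample a uniform graph on $V_0$. If it is stable, run the algorithm of Theorem 1.4 on $\Phi$, and replace the graph on the first $n$ vertices of $Y$ by $F$. We then regard $C$ as a subset of $Y$. Finally, sample all pairs meeting $W$ uniformly, and call the result $G$.

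Conditioned on stability, on $Y$, and on all pairs not contained in $Y$, the original graph on $Y$ is exactly uniform. Therefore $G$ is within distance $2^{-\Omega(n)}$ of uniform. The unstable case has probability $O(1/n)$. In that case we take every query to be $G$ and count the run as a failure.

**The queries.** For $v\in C$, define
$$f_v=\deg_G(v)-\theta-\sum_{u\in B}J_{uv},\qquad\alpha_v=(f_v+2b_v)\bmod4.$$
Set
$$c_v=\begin{cases}4(1+8n\alpha_v+64n^2\varphi_v)&v\in C,\\4n^5&v\in U\setminus C,\\0&\text{otherwise.}\end{cases}$$
For $X\subseteq C$ we have $c(X)\le n^4$. Since $|X|$ and $\alpha(X)$ are less than $8n$, the number $c(X)$ determines $|X|$, $\alpha(X)$ and $\varphi(X)$.

For $\tau=1,\dots,K$, obtain $G_\tau$ from $G$ by joining each $v\in U$ to $\tau c_v$ uniformly chosen non-neighbors in $W$. There are enough of these when $G$ is typical. A vertex with too few is left unchanged.

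**Lemma 4.2.** *Each $G_\tau$ is within distance $O(1/n)$ of $G(N,1/2)$.*

*Proof.* For $v\in U$, let $r_v$ be its number of neighbors in $W$ in the graph $G$. Condition on the output of Theorem 1.4, on all pairs outside $U\times W$, and on the residues $r_v\bmod4$. This fixes $c$.

The $r_v$ are now independent binomials, each conditioned on a residue class. Each is unimodal on its class, with largest mass $O(\sigma^{-1/2})$. In both $G$ and $G_\tau$, the neighborhoods in $W$ are uniform given their sizes.

The shift $\tau c_v$ is a multiple of 4 and is at most $12n^{21}$. When $|U|\le3n^8$, Fact 2.2 bounds the distance between the conditional laws of $G$ and $G_\tau$ by $O(n^{29}/\sqrt\sigma)=O(1/n)$. Lemma 4.1 covers the remaining case. ∎

In Steps 2–4 we assume that the planting took place and that $G$ is typical.

### 4.2 Step 2: Extracting the Small Cuts

The *defect* of a partition is the number of vertices outside a largest block. Call a graph on $s$ vertices *dense* if its minimum degree is at least $0.4s$ and every cut with both sides of size at least $s/10$ has at least $s^2/50$ edges. Dense graphs are connected. By (T2), every $G_\tau$ is dense.

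**Lemma 4.3.** *Consider a graph on $s\le N$ vertices. Give each partition $\pi$ the weight $\max\{\|(q-1)_{|\pi|-1}\|,\|(q-1)_{|\pi|}\|\}$.*

*(a) The partitions of defect $k\ge1$ have total weight at most $N^{5k}$.*

*(b) If the graph is dense, every partition of defect above $s/10$ cuts at least $s^2/50$ edges.*

*(c) If the graph is dense and $s\ge\sigma$, the weighted sum of $\Lambda^{-\mathrm{cut}(\pi)}$ over partitions with more than one block is at most $\Lambda^{-s/100}$.*

*Proof.* There are at most $N^{2k}$ partitions of defect $k$, each of weight at most $(2N)^{k+1}$. This gives (a).

If the defect exceeds $s/10$, some union of blocks has size in $[s/10,9s/10]$. This gives (b).

A partition of defect $k\le s/10$ cuts at least $k(0.4s-k)$ edges. Together with (b), this shows that every partition of defect $k$ cuts at least $ks/50$ edges. Summing $(N^5\Lambda^{-s/50})^k$ over $k\geq1$ gives (c). ∎

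For a vertex set $S$ in a graph on $[N]$, define
$$\mathcal E(S)=\sum_{v\in S}(\deg v-\theta)-\sum_{\{u,v\}\subseteq S}J_{uv},\qquad\kappa(S)=\sum_{\rho}(q-1)_{|\rho|}\,y^{-\mathrm{cut}(\rho)}.$$
Here $\rho$ ranges over the partitions of $S$, and its cut is taken in the subgraph induced by $S$. With $h_k=\theta k-\binom k2$, we have $\mathrm{cut}(S)=h_{|S|}+\mathcal E(S)$.

Put $k_1=2\sigma^2$. For $k\le k_1$, the partitions of defect $k$ contribute exactly $y^{-h_k}L_k$ to (1), where
$$L_k=\sum_{|S|=k}\kappa(S)\,y^{-\mathcal E(S)}.$$

**Lemma 4.4.** *From $T(G_\tau;x,y)$ we can compute $L_0(G_\tau),\dots,L_{k_1}(G_\tau)$ in polynomial time. If $|y|>1$, an approximation with relative error $|y|^{-2N^{4/3}}$ suffices.*

*Proof.* The degrees of $G_\tau$ are within $2\sigma^3\log N$ of $N/2$. Put $\delta=N/2-2\sigma^3\log N$. A partition of defect $k\in(k_1,N/10]$ cuts at least
$$k(\delta-k)=k_1(\delta-k_1)+(k-k_1)(\delta-k-k_1)\ge h_{k_1}+(k-k_1)N/3$$
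edges. Here we used $k_1(\delta-k_1)\ge h_{k_1}-O(\sigma^5\log N)$.

For $k>k_1$ we also have $k\log N=o((k-k_1)N)$, and $h_{k_1}\le N^{4/3}$. By Lemma 4.3(a,b),
$$\Big\|\mathcal Z(G_\tau)-\sum_{k\le k_1}y^{-h_k}L_k\Big\|\le\Lambda^{-h_{k_1}-0.3N}.$$

Every exponent of $y$ in $L_k$ has absolute value $O(\sigma^5\log N)$. We clear denominators using the corresponding power of $|y_1y_2|$ and the $k_1$-th power of the denominator of $q$. The resulting integers have $O(\sigma^5\log N)=o(N)$ bits. Since $h_{k+1}-h_k\ge N/4$, Lemma 2.4 applies with $g=N/4$.

Lemma 4.3(c) gives $\|\mathcal Z(G_\tau)\|\le2$. The permitted relative error therefore adds at most $2\Lambda^{-2N^{4/3}}$, and Lemma 2.4 still applies. ∎

From now on, $\mathcal E$ and $\kappa$ refer to the base graph $G$. A correct answer on $G_\tau$ gives us the exact value of
$$V_\tau=y^{\mathcal E(B)}\sum_{k\le k_1}L_k(G_\tau).$$

### 4.3 Step 3: An Approximating Polynomial

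Define
$$P(z)=\sum_{S\subseteq V_0,\ |S|\le k_1}\kappa(S)\,y^{\mathcal E(B)-\mathcal E(S)}z^{c(S)},\qquad w_j=\sum_{X\subseteq C,\ c(X)=j}y^{\mathcal E(B)-\mathcal E(B\cup X)}.$$
Our goal is to recover the numbers $w_j$. For $X\subseteq C$,
$$\mathcal E(B)-\mathcal E(B\cup X)=2e(X)-\binom{|X|}2-f(X).\tag{5}$$
By (T3) and the definition of $Y$, we have $|f_v|\le3n\sigma$ for $v\in C$. So (5) is at most $4n^2\sigma$ in absolute value.

**Lemma 4.5.** *The polynomial $P$ has the following properties.*

*(a) $\deg P\le12n^{13}$ and $\|P\|_1\le\Lambda^{n^{17}\sigma}$.*

*(b) $\|V_\tau-P(y^{-\tau})\|\le\Lambda^{-\sigma^2/4}$ for $1\le\tau\le K$.*

*(c) For every integer $\tau_*\ge n^3\sigma$,*
$$\Big\|P(y^{-\tau_*})-(q-1)\sum_{j=0}^{n^4}y^{-\tau_*j}w_j\Big\|\le\Lambda^{-R/4}.$$

*Proof.* Let $S\subseteq[N]$ have size at most $k_1$, and put $X=S\triangle B$. Then $|X|\le3\sigma^2$. Let $\bar\kappa(S)$ be the sum of the norms of the terms of $\kappa(S)$.

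**Claim: sets close to $B$ behave as one block.** Suppose that $|X|\le|B|/100$, and let $s=|S|$. By (T3), every vertex has at least $0.48|B|\ge0.4s$ neighbors in $S$.

Apply (T4) to $S$ twice, once with all signs positive and once with the signs of a bipartition. It follows that the sum of $J_{uv}$ across the bipartition is at most $n\sigma s$ in absolute value. A cut with both sides of size at least $s/10$ therefore has at least $(0.09s^2-n\sigma s)/2\ge s^2/50$ edges.

So $G[S]$ is dense, and Lemma 4.3(c) gives
$$\|\kappa(S)-(q-1)\|\le\Lambda^{-s/100},\qquad\bar\kappa(S)\le\|q-1\|+1.\tag{6}$$

If instead $|X|>|B|/100$, Lemma 4.3(a) gives $\bar\kappa(S)\le N^{11\sigma^2}\le\Lambda^{\sigma|X|}$. In both cases, $\bar\kappa(S)=O(\Lambda^{\sigma|X|})$.

**Claim: each term has a product bound.** Let $\chi_v=1$ on $S\setminus B$ and $\chi_v=-1$ on $B\setminus S$. Then
$$\mathcal E(S)-\mathcal E(B)=\sum_{v\in X}\chi_v\Big(\deg v-\theta-\sum_{u\in B\setminus\{v\}}J_{uv}\Big)-\sum_{\{u,v\}\subseteq X}\chi_u\chi_vJ_{uv}.$$
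By (T3) and (T4), this is at least $\sum_{v\in X}\big(\chi_v(\deg v-\theta)-2n\sigma\big)$. On $V_0$ we have $0\le\deg v-d_0(v)\le\sigma$. Using the definitions of $Y,U,B$ and (T2), we obtain
$$\bar\kappa(S)\Lambda^{\mathcal E(B)-\mathcal E(S)}\le O(1)\prod_{v\in X}\Lambda^{-\gamma_v},\qquad\gamma_v=\begin{cases}-4n\sigma&v\in C,\\-2R&v\in U\setminus C,\\R/2&v\in V_0\setminus U,\\\sigma^2/2&v\in W.\end{cases}\tag{7}$$

**Part (a).** The degree is at most $c(U)\le12n^{13}$. Summing the right side of (7) over $X\subseteq V_0$ gives at most
$$O(1)(1+\Lambda^{2R})^{3n^8}(1+\Lambda^{-R/2})^N\le\Lambda^{n^{17}\sigma}.$$

**Part (b).** If $S\subseteq V_0$, passing from $G$ to $G_\tau$ preserves $\kappa(S)$ and increases $\mathcal E(S)$ by exactly $\tau c(S)$. These sets contribute $P(y^{-\tau})$ to $V_\tau$.

For the remaining sets, adding edges cannot decrease any cut. So (7) also bounds their terms in $V_\tau$. Their total norm is at most
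$$\Lambda^{n^{17}\sigma}\big((1+\Lambda^{-\sigma^2/2})^\sigma-1\big)\le\Lambda^{-\sigma^2/4}.$$

**Part (c).** At $z=y^{-\tau_*}$, each vertex of $X\cap(U\setminus C)$ contributes an additional factor of norm $\Lambda^{-4n^5\tau_*}\le\Lambda^{-4R}$. By (7), the terms with $X\not\subseteq C$ have total norm at most
$$O(1)(1+\Lambda^{4n\sigma})^n\big((1+\Lambda^{-R/2})^N-1\big)\le\Lambda^{-R/3}.$$
Every $X\subseteq C$ occurs in $P$, since $|B|+n\le k_1$. By (5) and (6), replacing $\kappa(B\cup X)$ by $q-1$ in all these terms introduces error at most $2^n\Lambda^{4n^2\sigma-\sigma^2/(100n)}\le\Lambda^{-R}$. ∎

### 4.4 Step 4: Decoding from Approximate Values

The oracle may be wrong on most queries, and even its correct answers give only approximate values of $P$. It is enough to recover one further value of $P$, which we do by finding the roots of a univariate polynomial.

**Lemma 4.6.** *Suppose that we are given rationals $V'_1,\dots,V'_K$, with $V'_\tau=V_\tau$ for at least $K/n$ indices. In polynomial time we can list at most $3n$ vectors, one of which is $(w_0,\dots,w_{n^4})$.*

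*Proof.* By linear algebra, find a nonzero rational polynomial $Q(z,\zeta)$ with
$$\deg_zQ\le n^{15},\qquad\deg_\zeta Q\le3n,\qquad Q(y^{-\tau},V'_\tau)=0\quad(1\le\tau\le K).$$
It exists because there are more than $K$ unknown coefficients. Scale it so that the largest norm of a coefficient is 1.

The polynomial $Q(z,P(z))$ has degree at most $n^{15}+36n^{14}<K/n$. By Lemma 4.5(a,b), its value at $y^{-\tau}$ has norm at most $\Lambda^{-\sigma^2/4+O(n^{18}\sigma)}$ for each correct index $\tau$. Lemma 2.5 loses a further factor of $\Lambda^{O(n^{31})}$, so
$$\|Q(z,P(z))\|_1\le\Lambda^{-\sigma^2/5}.$$

Choose the integer $\tau_*\in[n^3\sigma,\ n^3\sigma+n^{15}]$ for which $g(\zeta)=Q(y^{-\tau_*},\zeta)$ has the largest $\|g\|_1$. Some power of $\zeta$ in $Q$ has a coefficient polynomial of $\|\cdot\|_1$-norm at least 1. Applying Lemma 2.5 to that polynomial gives a lower bound on $\|g\|_1$. With $P_*=P(y^{-\tau_*})$, we have
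$$\|g\|_1\ge\Lambda^{-O(n^{18}\sigma)},\qquad\|g(P_*)\|\le\Lambda^{-\sigma^2/5},\qquad\|P_*\|\le\Lambda^{n^{17}\sigma}.\tag{8}$$

**Claim: some root of $g$ is within $\Lambda^{-R}$ of $P_*$.** Suppose not, and let $\zeta_i$ be the roots with multiplicity. Then
$$g(\zeta)=g(P_*)\prod_i\Big(1+\frac{\zeta-P_*}{P_*-\zeta_i}\Big).$$
There are at most $3n$ factors, each of $\|\cdot\|_1$-norm at most $\Lambda^{2n^{17}\sigma}$. Hence $\|g\|_1\le\Lambda^{-\sigma^2/5+6n^{18}\sigma}$. This contradicts (8), since $\sigma=n^{60}$.

**Claim: we can list at most $3n$ rationals, one of them within $2\Lambda^{-R}$ of $P_*$.** In the real case, approximate all complex roots of $g$ to within $\Lambda^{-R}$ and take real parts. This takes time polynomial in $R$ and the bit length of $g$ [Pan02].

In the $\ell$-adic case, call a ball in $\mathbb Q_\ell$ with rational center $a$ and radius $r$ *live* if some algebraic root of $g$ is within $r$ of $a$. The Newton polygon of $g(a+\zeta)$ decides this. By the ultrametric inequality, there are at most $3n$ live balls of each radius.

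Start with the ball of radius $\Lambda^{n^{17}\sigma}$ about 0. Repeatedly split each live ball into $\ell$ smaller balls, until the radius is $\Lambda^{-R}$. The ball containing $P_*$ stays live throughout. Output the centers of the final live balls.

**Recovering the $w_j$.** Divide each candidate by $q-1\neq0$. By Lemma 4.5(c), one result is within
$$O(\Lambda^{-R/4})\le\Lambda^{-\tau_*(n^4+1)}$$
of $\sum_jy^{-\tau_*j}w_j$. By (5), the numbers $|y_1y_2|^{4n^2\sigma}w_j$ are integers with $O(n^2\sigma)=o(\tau_*)$ bits. Apply Lemma 2.4, with gap $\tau_*$, to each candidate, and discard those on which it fails. ∎

### 4.5 Average-Case Hardness of the Tutte Polynomial

*Proof of Theorem 1.2.* Let $\epsilon=N^{-1/1000}=n^{-0.36}$. Query the oracle on $G_1,\dots,G_K$. Apply Lemma 4.4 to each answer to obtain a proposed value $V'_\tau$ for $V_\tau$, using 0 if the procedure fails.

By Lemma 4.2, the expected fraction of correct answers is at least $\epsilon-O(1/n)$. So with probability at least $\epsilon-O(1/n)$, this fraction is at least $1/n$. Except with probability $O(1/n)$, the planting takes place, its output is sound, and $G$ is typical.

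All these events hold together with probability at least $\epsilon/2$. A random member of the list from Lemma 4.6 is therefore $(w_j)_j$ with probability at least $\epsilon/(6n)$.

Recall that $j=c(X)$ determines $|X|$, $\alpha(X)$ and $\varphi(X)$. Multiply $w_j$ by $y^{\binom{|X|}2+\alpha(X)}$. By (5), the result is
$$\sum_{X\subseteq C,\ c(X)=j}t^{e(X)}\prod_{v\in X}\lambda_v,\qquad\text{where }\ t=y^2,\quad\lambda_v=y^{\alpha_v-f_v}.$$
Take $p$ from Fact 2.1, so that $t\equiv-1\pmod p$. Since $\alpha_v-f_v\equiv2b_v\pmod4$, we also have $\lambda_v\equiv(-1)^{b_v}\pmod p$.

Summing over the appropriate indices $j$ gives $I$ and $I_0$, and Theorem 1.4 gives $\#\Phi$. The reduction runs in polynomial time and succeeds with probability at least $1/\mathrm{poly}(m)$. Lemma 2.3 finishes the proof. ∎

## 5 From the Framework to Spin Glasses with ±1 Couplings

Here the external fields give direct access to vertex weights, so exact interpolation suffices.

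*Proof of Theorem 1.3.* Let $\epsilon=n^{-k}$. Apply Theorem 1.4 to $\Phi$, and let $J_{uv}=1$ exactly on the edges of $F$. Sample $B$ and $B'$ from their laws, up to exponentially small error in distance.

For $v\in C$, put $\alpha_v=(2b_v-\deg_Fv)\bmod4$. Call $(\alpha_v,\varphi_v)$ the *class* of $v$, and number the classes $1,\dots,32$. Define the polynomial $P(z_0,\dots,z_{32})$ to be the value of $Z_{\rm SK}$ after adding $z_0$ to every $B'_v$ and adding $z_{\mathrm{class}(v)}$ to $B_v$ for every $v\in C$.

**Claim: if the output is sound, $P$ determines $\#\Phi$.** Let $r=w_{+1}/w_{-1}$. The polynomial $P$ has degree at most $n$, and its homogeneous part of degree $n$ is
$$\sum_{X\subseteq C}z_0^{\,n-|X|}\,w_{-1}^{|X|(n-|X|)}\,r^{-2e(X)}\prod_{v\in X}r^{\deg_Fv}z_{\mathrm{class}(v)}.$$
Each monomial determines $|X|$, $\alpha(X)$ and $\varphi(X)$. Rescaling and adding coefficients therefore gives $I$ and $I_0$ for $t=r^{-2}$ and $\lambda_v=r^{\deg_Fv+\alpha_v}$. These weights satisfy the conditions of Theorem 1.4, with $p$ taken from Fact 2.1.

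**Claim: we can find $P$ with inverse polynomial probability.** Set $A=200n^k$ and $K=nA^{34}$. Query the oracle on the instances corresponding to all $z\in[K]^{33}$.

The variable $2^Le^g$ has a unimodal density bounded by $O(2^{-L})$. By Fact 2.2, each query is within distance $O(nK2^{-L})+2^{-\Omega(n)}$ of the input distribution. For large enough $c_k$ this is at most $\epsilon/4$. So with probability at least $\epsilon/4$, the output of Theorem 1.4 is sound and at least an $\epsilon/4$ fraction of the answers are correct.

Find a nonzero rational polynomial $Q(z,\zeta)$ that vanishes on all $K^{33}$ query-answer pairs, with degree at most $K/A$ in each $z_i$ and at most $A^{33}$ in $\zeta$. Counting coefficients shows that one exists. The polynomial $Q(z,P(z))$ has total degree at most
$$33K/A+nA^{33}=34K/A<\epsilon K/4.$$
It vanishes on at least an $\epsilon/4$ fraction of the grid, so it is zero by the Schwartz–Zippel lemma. Thus $\zeta-P(z)$ divides $Q$.

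Rational polynomials in a fixed number of variables can be factored in time polynomial in their degree and bit length [Kal85]. This gives at most $A^{33}$ candidates for $P$. We choose one at random, compute the corresponding value of $\#\Phi$, and apply Lemma 2.3. ∎

## 6 Discussion and Future Work

We do not classify the lines $y\in\{-1,0,1\}$. They contain the numbers of forests, $T(G;2,1)$, and of acyclic orientations, $T(G;2,0)$. On these lines no absolute value makes $y$ large, so Step 2 has no analogue.

Theorem 1.3 uses the external fields. Our argument does not cover $\pm1$ couplings with no field, or the permanent of a uniform $0/1$ matrix.

It would also be interesting to treat other edge densities, and to lower the success probability in Theorem 1.2 to every inverse polynomial. For the latter, the obstacle is that a degree can be shifted by only about $\sqrt N$ before the change becomes visible. This limits the number of interpolation points.
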